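\documentclass[a4paper,10pt,twoside]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\def\RR{\mathbb{R}}
\def\MM{\mathbb{M}}
\def\DD{\mathbb{D}}
\def\FF{\mathbb{F}}
\def\A{\mathcal{A}}
\def\R{\mathcal{R}}
\def\Sm{\mathcal{S}}
\def\X{\mathcal{X}}
\def\Q{\mathcal{Q}}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}
\def\wto{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Density and relaxation under determinant constraints]{Density and relaxation theorems under constraints on the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

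\begin{document}

\begin{abstract}
We approximate maps in $W^{1,p}(\Omega;\RR^N)$ while keeping their Jacobian positive, or equal to one. For $p<N$, deformations which are smooth outside a finite set are dense in energy. For $p<N-1$ the finite set can be removed when part of the boundary is free. This fails for every $p\geq N-1$. For both classes we compute the relaxed energy. The approximations are not required to be injective.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction}
Let $\Omega\subset\RR^N$, $N\geq2$, be a bounded open set with Lipschitz boundary, and let $\MM$ be the space of real $N\times N$ matrices. A deformation $u:\Omega\to\RR^N$ has the energy
$$
I(u):=\int_\Omega W(\nabla u(x))dx,
$$
where $W:\MM\to[0,+\infty]$. Fix $p\in[1,+\infty[$ and an interval $J\subset\RR$ containing $1$, and put $\DD:=\{\xi\in\MM:\det\xi\in J\}$. The main cases are $J=\{1\}$ (incompressibility), $J=]0,+\infty[$ (preservation of orientation) and $J=\RR$. Throughout the paper we assume:
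\begin{itemize}
\item[(C$_1$)] \emph{the restriction of $W$ to $\DD$ is finite and continuous, and $W=+\infty$ outside $\DD$;}
\item[(C$_2$)] \emph{for every compact $J'\subset J$ there exists $c\geq1$ such that}
$$
\hbox{\emph{if }}\det\xi\in J'\hbox{\emph{ then }}W(\xi)\leq c(1+|\xi|^p).
$$
\end{itemize}
Nothing is assumed on the behavior of $W$ as $\det\xi$ approaches an end of $J$ that does not belong to $J$.

Finite energy forces $\det\nabla u\in J$ a.e. Mollification, cut-off and interpolation all destroy this constraint. Can $u$ nevertheless be approximated by regular deformations which satisfy it, with convergence of the energy? This approximation problem goes back to Ball (see \cite{ball02}). Conti and Dolzmann \cite[Sect.~2.4]{CD} single it out as an unsolved obstacle in relaxation theory. We solve it for smooth approximations, in all dimensions and for all exponents.

Let $\Gamma\subset\partial\Omega$ be closed, possibly empty. Let $g\in C^\infty(\RR^N;\RR^N)$ satisfy $\det\nabla g\in J\cap]0,+\infty[$ everywhere. The admissible class $\A$ is the closure in $W^{1,p}(\Omega;\RR^N)$ of the restrictions of the maps in $g+C_c^\infty(\RR^N\setminus\Gamma;\RR^N)$. Thus $\A=g+W^{1,p}_0(\Omega;\RR^N)$ if $\Gamma=\partial\Omega$, and $\A=W^{1,p}(\Omega;\RR^N)$ if $\Gamma=\emptyset$. We use two classes of regular deformations.
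\begin{itemize}
\item $\Sm$ consists of the maps $w$ which are $C^\infty$ near $\overline\Omega$, equal $g$ near $\Gamma$, and satisfy $\det\nabla w\in J$ everywhere.
\item $\R$ consists of the bounded maps $w$ which have the same properties outside a finite set $\Sigma\subset\Omega$ and satisfy $|\nabla w|\leq C(1+\dist(\cdot,\Sigma)^{-1})$ for some $C$.
\end{itemize}
Denote by $\Q_pW$ the greatest nonnegative quasiconvex function of $p$-polynomial growth which lies below $W$, if there is one. For a class $\X\subset\A$ consider the following assertions, where ``$\wto$'' is weak convergence in $W^{1,p}(\Omega;\RR^N)$:
\begin{itemize}
\item[(R$_1$)] \emph{if $u\in\A$ and $I(u)<+\infty$, then there are $u_n\in\X$ such that $u_n\to u$ in $W^{1,p}(\Omega;\RR^N)$ and $W(\nabla u_n)\to W(\nabla u)$ in $L^1(\Omega)$;}
\item[(R$_2$)] \emph{if $p>1$ and $W$ is coercive, i.e., $W\geq C|\cdot|^p$ for some $C>0$, then $\Q_pW$ exists and, for every $u\in\A$,}
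$$
\inf\Big\{\liminf_{n\to+\infty}I(u_n):\X\ni u_n\wto u\Big\}=\int_\Omega\Q_pW(\nabla u(x))dx.
$$
\end{itemize}
We prove the following theorems.

\begin{theorem}[$p<N$]\label{ThR}
If $1\leq p<N$, then {\rm(R$_1$)} and {\rm(R$_2$)} hold for $\X=\R$.
\end{theorem}

\begin{theorem}[$p<N-1$]\label{ThS}
If $1\leq p<N-1$ and $\RR^N\setminus\Gamma$ is connected, then {\rm(R$_1$)} and {\rm(R$_2$)} hold for $\X=\Sm$.
\end{theorem}

\begin{theorem}[$p\geq N-1$]\label{ThNo}
If $p\geq N-1$, there exists $u\in W^{1,p}(\Omega;\RR^N)$ with $\det\nabla u=1$ a.e.\ which is not a strong $W^{1,p}$ limit of $C^1$ maps with positive Jacobian. If moreover $p<N$, one can choose $u$ so that it is not a strong limit of locally Lipschitz maps with nonnegative Jacobian.
\end{theorem}

So smooth maps with Jacobian one are dense among $W^{1,p}$ maps with Jacobian one if and only if $p<N-1$. The same is true for positive Jacobian. Theorems \ref{ThR} and \ref{ThS} apply to
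$$
W(\xi)=|\xi|^p+h(\det\xi)
$$
with any continuous $h:J\to[0,+\infty[$, extended by $+\infty$. In particular, Theorem \ref{ThR} covers the three-dimensional neo-Hookean energies ($p=2$), compressible or not.

If $J$ is open and $g$ is affine, we may interpolate the maps of $\Sm$ on fine regular triangulations. The interpolants converge in $W^{1,\infty}$, so Theorem \ref{ThS} then also holds with piecewise affine maps in place of $\Sm$.

\subsection{Outline of the paper}
We start from an idea of Anza Hafsa and Mandallena \cite{AM}. Their energies blow up as $\det\xi\to0$ but allow $\det\xi<0$. They move a matrix off the forbidden set by finitely many successive perturbations $\nu\otimes\nabla\varphi$, and bound the resulting envelope by $c(1+|\xi|^p)$. Relaxation then reduces to the classical theorem for integrands of $p$-polynomial growth.

When orientation reversal is forbidden, Lipschitz perturbations cannot do this, because the determinant is a null Lagrangian. We show that $N$ successive rank-one perturbations still suffice, if each one is allowed to fail in finitely many small holes. The holes are then traded for point singularities, and the cost keeps its $p$-polynomial growth.

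We first describe these singularities. Write $y=(y',y_N)$. For $\beta\in]0,1]$ put
$$
q:=N-1+\beta,\qquad\delta_ty:=(ty',t^\beta y_N)\quad(t>0).
$$
Each $y\neq0$ is uniquely $\delta_t\theta$ with $t>0$ and $|\theta|=1$. Define
$$
\Psi(\delta_t\theta):=\delta_{(1+t^q)^{1/q}}\,\theta.
$$
For $\beta=1$ this is the incompressible radial cavitation of \cite{ball82}. We say that $w$ has a \emph{$\beta$-singularity} at $a$ if
$$
w=H\circ\Psi\circ\psi\quad\hbox{in a punctured neighborhood of }a,
$$
where $H$ is smooth near the unit sphere and $\psi$ is a smooth local diffeomorphism with $\psi(a)=0$ and constant positive Jacobian.

Let $\R_\beta$ be the class of maps $w\in C^\infty(\RR^N\setminus\Sigma;\RR^N)$, with $\Sigma$ finite and disjoint from $\partial\Omega$, such that:
\begin{itemize}
\item $w$ has a $\beta$-singularity at each point of $\Sigma$;
\item $w=g$ outside a compact subset of $\RR^N\setminus\Gamma$;
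\item on each bounded set, $\det\nabla w$ stays in a compact subset of $J$.
\end{itemize}
For $p<q$ these maps, restricted to $\Omega$, belong to $\A$ (see Lemma \ref{LemPsi}). All our positive results come from the following theorem.

\begin{theorem}\label{Central}
Let $p<N-1+\beta$. There exists $\lambda>0$, independent of $\Gamma$, with the following property. For every $u\in\A$, every measurable $G\subset\Omega$ with $W(\nabla u)\in L^1(G)$ and every $\eps>0$, there is $w\in\R_\beta$ such that $\|w-u\|_{L^p(\Omega)}\leq\eps$ and
\begin{equation}\label{CentralEst}
\int_\Omega\Big(|\nabla w-\nabla u|^p+|W(\nabla w)-f|\Big)dx\leq\lambda\int_{\Omega\setminus G}(1+|\nabla u|^p)dx+\eps,
\end{equation}
where $f:=W(\nabla u)$ on $G$ and $f:=0$ on $\Omega\setminus G$.
\end{theorem}

\begin{corollary}\label{Cor}
If $p<N-1+\beta$, then {\rm(R$_1$)} and {\rm(R$_2$)} hold for $\X=\R_\beta$.
\end{corollary}

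Let $\FF$ be the set of matrices whose first $N-1$ rows are linearly independent. Theorem \ref{Central} rests on the next proposition, which replaces a matrix field by a gradient with essentially the same determinant. Its constant does not depend on how degenerate the field is.

\begin{proposition}\label{Core}
Let $p<N-1+\beta$. There exists $C_0=C_0(N,p,\beta)$ with the following property. Suppose that:
\begin{itemize}
\item $U\subset\RR^N$ is open, $D\subset U$ is compact, $v\in C^\infty(U;\RR^N)$ and $\Xi\in C^\infty(U;\FF)${\rm;}
\item $E\subset U$ is open and contains the closure in $U$ of $\{\Xi\neq\nabla v\}${\rm;}
\item $M$ is continuous on $U$ and $|\nabla v|+|\Xi|\leq M${\rm;}
\item $\mu$ is a finite absolutely continuous measure concentrated on $D\cap E$, the set $Z\subset\RR^N$ is Lebesgue negligible, and $\eps>0$.
\end{itemize}
Then there are an open set $U'$ with $D\subset U'\subset U$, a finite set $\Sigma\subset(U'\cap E)\setminus Z$, and $w\in C^\infty(U'\setminus\Sigma;\RR^N)$ with a $\beta$-singularity at each point of $\Sigma$, such that:
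\begin{itemize}
\item[(i)] $|w-v|\leq\eps$, and $w=v$ outside a compact subset of $E${\rm;}
\item[(ii)] for each $x\in U'\setminus\Sigma$ there is $x^*\in U$ with $|x-x^*|\leq\eps$ and $\det\nabla w(x)=\det\Xi(x^*)${\rm;}
\item[(iii)] $\int|\nabla w|^pd\mu\leq C_0\int M^pd\mu$.
\end{itemize}
\end{proposition}

The parameter $\beta$ is needed only for Theorem \ref{ThS}. When $\beta$ is small, the singularities can be pushed out of the body at negligible cost.

\begin{proposition}\label{Vent}
If $p(1+\beta)<N-1$ and $\RR^N\setminus\Gamma$ is connected, then for every $w\in\R_\beta$ there are $w_n\in\Sm$ such that $w_n\to w$ in $W^{1,p}(\Omega;\RR^N)$ and $W(\nabla w_n)\to W(\nabla w)$ in $L^1(\Omega)$.
\end{proposition}

The closest earlier work is that of Koumatos, Rindler and Wiedemann \cite{KRW1,KRW2}. For $1<p<N$ they showed that gradient Young measures supported in a determinant constraint are generated by Sobolev maps satisfying it, and they deduced relaxation results for integrands of $p$-polynomial growth. Their maps come from an infinite convex integration scheme, with no smoothness. The new points here are the strong approximation (R$_1$) and the regularity of the competitors in (R$_2$).

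Conti and Dolzmann \cite{CD} bounded the relaxed energy from above by the envelope defined with Lipschitz test functions. When $J=]0,+\infty[$, that envelope is infinite for $\det\xi\leq0$. In the setting of Theorem \ref{ThS} it is therefore not the relaxed density, although all competitors are smooth.

For $J=\RR$, (R$_2$) is a problem of relaxation below the growth exponent. For integrands of growth $N$, the results of Fonseca and Mal\'y \cite{FM} and of Bouchitt\'e, Fonseca and Mal\'y \cite{BFM} cover $p>N-1$. Mal\'y \cite{maly} showed that polyconvex integrals can fail to be lower semicontinuous along smooth maps when $p<N-1$. Under (C$_1$) and (C$_2$), Theorem \ref{ThS} identifies the relaxed functional in that range.

The Ball--Evans problem asks instead for the approximation of Sobolev \emph{homeomorphisms} by diffeomorphisms. It is solved in the plane \cite{IKO,HP} and, recently, in dimension three \cite{OAI}; see \cite{hencl} for a survey. Those theorems concern convergence in norm. They prescribe neither the value of the Jacobian nor the convergence of a singular energy. We control both, but our approximations may overlap even when $u$ is injective.

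Several devices are borrowed. Replacing one row at a time comes from the removal of singularities of Gromov and Eliashberg \cite{GE}. Averaging over translations to estimate a composition comes from \cite{CD}. The use of thin tubes is in the spirit of \cite{maly}. The class $\R$ imitates the one used by Bethuel \cite{bethuel} for maps into manifolds.

Theorems \ref{ThR} and \ref{ThS} are deduced in Sect.~1.3. Section 2 collects the tools. Theorem \ref{Central} and Corollary \ref{Cor} are proved in Section 3, Propositions \ref{Core} and \ref{Vent} in Section 4, and Theorem \ref{ThNo} in Section 5.

\subsection{Proof of Theorems \ref{ThR} and \ref{ThS}}
Once $\Q_pW$ exists, the inequality ``$\geq$'' in (R$_2$) holds for every class $\X\subset\A$, by Theorem \ref{Classical}(ii) below. For $p<N$ we have $\R_1\subset\R\subset\A$, so Theorem \ref{ThR} follows from Corollary \ref{Cor} with $\beta=1$. If $p<N-1$, choose $\beta$ with $p(1+\beta)<N-1$. Theorem \ref{ThS} then follows from Corollary \ref{Cor}, Proposition \ref{Vent} and a diagonal argument.\hfill$\square$

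\section{Preliminaries}

We write $B(x,r)$ for an open ball and $B_r:=B(0,r)$. Matrices carry the Euclidean norm, and $\xi_1,\dots,\xi_N$ denote the \emph{rows} of $\xi$. Let $Y(\xi)$ be the cross product of the first $N-1$ rows, so that $\det\xi=Y(\xi)\cdot\xi_N$. Then $|Y(\xi)|$ is the $(N-1)$-volume spanned by these rows, and $\FF=\{Y\neq0\}$.

\begin{lemma}\label{LemF}
The set $\DD\cap\FF$ is dense in $\DD$, and any two of its points are joined by a smooth path in $\DD\cap\FF$.
\end{lemma}
\begin{proof}
Invertible matrices belong to $\FF$. A singular matrix is a limit of matrices of rank $N-1$. After multiplication on the left by a rotation close to the identity, the linear relation between the rows of such a matrix involves the last row. The matrix then belongs to $\FF$. This proves density.

A matrix in $\FF$ is smoothly parametrized by its first $N-1$ rows, the coefficients of the projection of $\xi_N$ on their span, and its determinant. The set of $(N-1)$-frames in $\RR^N$ is open and connected, and $J$ is an interval. This gives the paths.
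\end{proof}

Write $\varrho(y):=t$ if $y=\delta_t\theta$ with $|\theta|=1$. The function $\varrho$ is smooth on $\RR^N\setminus\{0\}$, and $\varrho(y)\geq|y'|$.

\begin{lemma}\label{LemPsi}
The map $\Psi$ is a diffeomorphism of $\RR^N\setminus\{0\}$ onto $\{|y|>1\}$ with Jacobian one. Its cluster set at $0$ is the unit sphere. On $B_1\setminus\{0\}$,
$$
|\nabla\Psi|\leq C\varrho^{-1}\quad\hbox{and}\quad|\partial_N\Psi|\leq C\varrho^{-\beta}.
$$
In particular, $\nabla\Psi\in L^p(B_1)$ for $p<q$.
\end{lemma}
\begin{proof}
Since $\det\delta_t=t^q$, Lebesgue measure has the form $t^{q-1}dt\,dm(\theta)$ for a finite measure $m$ on the sphere. The map $\Psi$ fixes $\theta$ and adds $1$ to $t^q$, which gives the first two assertions.

For $\varrho\leq1$, $\Psi(y)$ is a smooth function of $\theta(y)$ and $\varrho(y)^q$. These are homogeneous under $\delta_t$, of degrees $0$ and $q\geq1$. Differentiation in $y'$ lowers the degree by $1$, and differentiation in $y_N$ lowers it by $\beta$. This gives the bounds.
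\end{proof}

A bounded map which is smooth outside a finite set and has gradient in $L^p$ belongs to $W^{1,p}$, since $N\geq2$. So maps with $\beta$-singularities are locally in $W^{1,p}$ for $p<q$.

We use Moser's theorem in its compactly supported form.

\begin{theorem}[Moser \cite{moser}]\label{Moser}
Let $V\subset\RR^N$ be open and connected. Let $f_1,f_2\in C^\infty(V)$ be positive, and suppose that $f_1-f_2$ has compact support and zero integral. Then there is a smooth diffeomorphism $\Theta$ of $V$, equal to the identity outside a compact set, such that $f_2(\Theta)\det\nabla\Theta=f_1$.
\end{theorem}

The next lemma is standard, and we recall its proof.

\begin{lemma}\label{Germs}
Let $V\subset\RR^N$ be open and connected, and let $b_1,\dots,b_m\in V$ be distinct. Let $\phi_i$ be smooth near $b_i$ with $\det\nabla\phi_i=1$, and assume that the $\phi_i(b_i)$ are distinct points of $V$. Then there is a smooth diffeomorphism $\Lambda$ of $\RR^N$ with Jacobian one, equal to the identity outside a compact subset of $V$, such that $\Lambda=\phi_i$ near $b_i$ for each $i$.
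\end{lemma}
\begin{proof}
Since $N\geq2$, there are smooth paths $\gamma_i$ in $V$ from $b_i$ to $\phi_i(b_i)$ which occupy distinct points at each time. The maps $x\mapsto(\phi_i(b_i+tx)-\phi_i(b_i))/t$ extend smoothly to $t=0$, where they equal $\nabla\phi_i(b_i)$, and $SL(N)$ is connected. Hence there is a smooth family $\phi_{i,t}$ of volume-preserving embeddings of a small ball around $b_i$ with $\phi_{i,0}={\rm id}$, $\phi_{i,1}=\phi_i$ and $\phi_{i,t}(b_i)=\gamma_i(t)$.

For small $r$ the balls $B(\gamma_i(t),2r)$ are disjoint and lie in $V$, and the velocity field of $\phi_{i,t}$ is defined and divergence free on the $i$-th ball. By Poincar\'e's lemma this field is the divergence of a skew-symmetric matrix field depending smoothly on $t$. Multiply that matrix field by a cut-off supported in $B(\gamma_i(t),r)$ and equal to one near $\gamma_i(t)$, take the divergence, and sum over $i$. The flow of the resulting field at time one is $\Lambda$.
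\end{proof}

Finally, we recall the classical theory for integrands of $p$-polynomial growth. Here $\Q f$ is the greatest quasiconvex function below $f$.

\begin{theorem}[{Dacorogna \cite[Theorem 9.1]{daco}, Acerbi--Fusco \cite{AF}}]\label{Classical}
Let $p>1$, and let $f:\MM\to[0,+\infty[$ be Borel measurable with $f\leq c(1+|\cdot|^p)$.
\begin{itemize}
\item[(i)] For every $u\in W^{1,p}(\Omega;\RR^N)$ there are $u_n\in u+W^{1,p}_0(\Omega;\RR^N)$ such that $u_n\to u$ in $L^p$ and $\int_\Omega f(\nabla u_n)dx\to\int_\Omega\Q f(\nabla u)dx$.
\item[(ii)] If $f$ is quasiconvex, then $u\mapsto\int_\Omega f(\nabla u)dx$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\RR^N)$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{Central} and Corollary \ref{Cor}}

\subsection{Proof of Theorem \ref{Central}}
Fix $u$, $G$ and $f$ as in the statement. We first make $u$ affine on most of $G$, ignoring the constraint elsewhere.

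\begin{lemma}\label{Affine}
For every $\eta>0$ there are $v\in g+C_c^\infty(\RR^N\setminus\Gamma;\RR^N)$, finitely many disjoint closed balls $K_i\subset\Omega$, and matrices $\xi^i\in\DD\cap\FF$, such that $\nabla v=\xi^i$ on $K_i$ and, with $K:=\cup_iK_i$,
$$
\|v-u\|_{W^{1,p}(\Omega)}\leq\eta,\qquad|K\triangle G|\leq\eta,\qquad\int_K|W(\nabla v)-f|dx\leq\eta.
$$
\end{lemma}
\begin{proof}
Fix $t\in]0,1/2[$. Almost every $x\in G$ satisfies $\nabla u(x)\in\DD$ and is a density point of $G$, a Lebesgue point of $f$, an $L^p$-Lebesgue point of $\nabla u$, and a point of $L^p$-differentiability of $u$. For such an $x$, Lemma \ref{LemF} and (C$_1$) give $\xi\in\DD\cap\FF$ with $|\xi-\nabla u(x)|<t^2$ and $|W(\xi)-f(x)|<t$. Put $\ell(y):=u(x)+\xi(y-x)$. For all small $r<1$, the ball $B=\overline{B(x,r)}$ lies in $\Omega$ and satisfies $|B\setminus G|\leq t|B|$ and
$$
\int_B\big(|\nabla u-\xi|^p+r^{-p}|u-\ell|^p\big)dy\leq3t^{2p}|B|,\qquad\int_B|W(\xi)-f|dy\leq2t|B|.
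$$

By Vitali's theorem, finitely many disjoint balls of this kind cover $G$ up to a set of measure at most $t$. Denote their data by $x_i,r_i,\xi^i,\ell_i$, and put $K_i:=\overline{B(x_i,(1-t)r_i)}$. Choose $\zeta_i\in C_c^\infty(B(x_i,r_i);[0,1])$ with $\zeta_i=1$ on $K_i$ and $|\nabla\zeta_i|\leq2/(tr_i)$. Then
$$
\Big\|\sum_i\zeta_i(\ell_i-u)\Big\|_{W^{1,p}(\Omega)}\leq Ct,\qquad|K\triangle G|\leq Ct,\qquad\sum_i\int_{K_i}|W(\xi^i)-f|dx\leq Ct,
$$
with $C$ independent of $t$. Take $t$ small. Then take $v_0\in g+C_c^\infty(\RR^N\setminus\Gamma;\RR^N)$ close enough to $u$ in $W^{1,p}(\Omega;\RR^N)$, and set $v:=v_0+\sum_i\zeta_i(\ell_i-v_0)$.
\end{proof}

Fix $\eta$, and let $v$, $K_i$, $\xi^i$ be given by Lemma \ref{Affine}. From now on $r_i$ is the radius of $K_i$, and $0<\tau<\min\{1,\min_ir_i/3\}$.

\smallskip
\emph{Step} 1. \emph{We construct a field $\Xi$ which satisfies the constraint.} The field $\nabla g$ takes values in $\DD\cap\FF$. Contracting $K_i$ to its center and using Lemma \ref{LemF}, we obtain a smooth map $\Xi^i:K_i\times[0,1]\to\DD\cap\FF$, independent of $\tau$, with $\Xi^i(x,0)=\nabla g(x)$ and $\Xi^i(x,1)=\xi^i$. Let $s_i:K_i\to[0,1]$ be smooth, zero near $\partial K_i$, and equal to one on the concentric ball of radius $r_i-\tau$. Set
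$$
\Xi(x):=\Xi^i(x,s_i(x))\hbox{ on }K_i,\qquad\Xi:=\nabla g\hbox{ outside }K.
$$
Then $\Xi\in C^\infty(\RR^N;\DD\cap\FF)$, and $M:=|\nabla v|+|\Xi|$ is bounded on $\Omega$ independently of $\tau$.

Let $J_0$ be the image of $\{\dist(\cdot,\Omega)\leq1\}$ under $\det\nabla g$. Let $J_1$ be the union of $J_0$ and the ranges of the functions $\det\Xi^i$. Both are compact subsets of $J$. Let $c_0\leq c_1$ be corresponding constants in (C$_2$). Note that $c_0$ is independent of $u$, $\eta$ and $\tau$, and that $c_1$ is independent of $\tau$. Put
$$
T:=\{\dist(\cdot,\partial K)\leq3\tau\},\qquad\omega:=c_1\hbox{ on }T,\qquad\omega:=c_0\hbox{ elsewhere}.
$$

\smallskip
\emph{Step} 2. \emph{We apply Proposition \ref{Core}.} Let $K'$ be the union of the closed balls concentric with the $K_i$ and of radii $r_i-2\tau$. Let $O$ be a bounded open set containing $K\cup\supp(v-g)$, with $\overline O\cap\Gamma=\emptyset$. Apply the proposition with precision $\tau$ and
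$$
U=\RR^N,\quad D=\overline O\cup\overline\Omega,\quad E=O\setminus K',\quad Z=\partial\Omega,\quad\mu=\omega\,1_{E\cap\Omega}\,dx.
$$
Extend the resulting map $w$ by $g$. By (i) and (ii), $w\in\R_\beta$, $|w-v|\leq\tau$, and $w=v$ on $K'$.

By (ii), $\det\nabla w\in J_1$ on $\Omega$. A point of $\Omega\setminus(K'\cup T)$ is at distance greater than $3\tau$ from $K$, so $\det\nabla w\in J_0$ there. Hence $W(\nabla w)\leq\omega(1+|\nabla w|^p)$ on $\Omega\setminus K'$. We now use (iii) on $E\cap\Omega$, and $w=g$ on $\Omega\setminus O$, to obtain
$$
\int_{\Omega\setminus K'}\big(|\nabla w|^p+W(\nabla w)\big)dx\leq2(1+C_0)\int_{\Omega\setminus K'}\omega\,(1+M^p)dx.
$$
As $\tau\to0$ we have $|T|\to0$. The last integral therefore tends to
$$
c_0\int_{\Omega\setminus K}\big(1+(|\nabla v|+|\nabla g|)^p\big)dx.
$$

\smallskip
\emph{Step} 3. \emph{Conclusion.} Split the left-hand side of (\ref{CentralEst}) into integrals over $K'$ and $\Omega\setminus K'$. By Step 2 and Lemma \ref{Affine}, its upper limit as $\tau\to0$ is at most
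$$
\eta^p+\eta+\int_{\Omega\setminus K}f\,dx+C_1\int_{\Omega\setminus K}\big(1+|\nabla u|^p+|\nabla v|^p\big)dx,
$$
where $C_1$ depends only on $p$, $C_0$, $c_0$ and $\max_{\overline\Omega}|\nabla g|$. As $\eta\to0$, this tends to $C_1\int_{\Omega\setminus G}(1+2|\nabla u|^p)dx$. The theorem follows with $\lambda=2C_1$, on choosing first $\eta$ and then $\tau$ small.\hfill$\square$

\subsection{Proof of Corollary \ref{Cor}}
Assertion (R$_1$) is Theorem \ref{Central} with $G=\Omega$.

Assume that $p>1$ and that $W$ is coercive. Put
$$
W_\lambda(\xi):=\min\{W(\xi),\lambda(1+|\xi|^p)\}.
$$
Given $u\in\A$, apply Theorem \ref{Central} with $G=\{W(\nabla u)\leq\lambda(1+|\nabla u|^p)\}$. We get $w\in\R_\beta$ with
$$
\|w-u\|_{L^p(\Omega)}\leq\eps\quad\hbox{and}\quad I(w)\leq\int_\Omega W_\lambda(\nabla u)dx+\eps.
$$
Apply this to each term of the sequence given by Theorem \ref{Classical}(i) for $W_\lambda$. We find $w_n\in\R_\beta$ such that $w_n\to u$ in $L^p$ and
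\begin{equation}\label{Upper}
\limsup_{n\to+\infty}I(w_n)\leq\int_\Omega\Q W_\lambda(\nabla u)dx.
\end{equation}
By coercivity, $w_n\wto u$.

Let $h$ be quasiconvex, of $p$-polynomial growth, with $0\leq h\leq W$. Since $\lambda$ does not depend on $\Gamma$, we may use (\ref{Upper}) with $\Gamma=\emptyset$ and $u(x)=\xi x$. Theorem \ref{Classical}(ii) then gives $h(\xi)\leq\Q W_\lambda(\xi)$. As $\Q W_\lambda$ is itself such a function $h$, we conclude that $\Q_pW$ exists and equals $\Q W_\lambda$. Now (\ref{Upper}) gives ``$\leq$'' in (R$_2$), and Theorem \ref{Classical}(ii) gives ``$\geq$''.\hfill$\square$

\section{Proof of Propositions \ref{Core} and \ref{Vent}}

\subsection{Proof of Proposition \ref{Core}}
We need two lemmas. The first gives a volume-preserving map which misses a ball. Composing with it will hide the holes.

\begin{lemma}\label{Sigma}
There are $R>3$, $a\in B_R$ and $\sigma_0\in C^\infty(\RR^N\setminus\{a\};\RR^N)$, depending only on $N$ and $\beta$, such that:
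\begin{itemize}
\item[(i)] $\det\nabla\sigma_0=1$, and $\sigma_0$ has a $\beta$-singularity at $a${\rm;}
\item[(ii)] $\sigma_0$ is the identity outside a compact subset of $B_R${\rm;}
\item[(iii)] $\sigma_0(B_R\setminus\{a\})\subset B_R\setminus B_3$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $V:=\{|y|>1\}$. Choose a smooth function $\rho$ on $]0,+\infty[$ with $\rho'>0$, $\rho(t)=(1+t^q)^{1/q}$ for $t\leq1$, and $\rho(t)=t$ for $t\geq3$. Then $\Psi_1(\delta_t\theta):=\delta_{\rho(t)}\theta$ is a diffeomorphism of $\RR^N\setminus\{0\}$ onto $V$. It equals $\Psi$ near $0$ and the identity near infinity. Its inverse has a Jacobian $f_1$ which satisfies
$$
f_1-1\in C_c^\infty(V)\quad\hbox{and}\quad\int_V(f_1-1)dy=|B_1|.
$$

We recover the volume $|B_1|$ by a shear which overlaps itself. Let $\alpha\geq0$ be smooth on $\RR^{N-1}$, supported in $\{|y'|<1/4\}$, with $\int\alpha=|B_1|$. Let $\gamma$ be smooth on $\RR$, zero outside $[-3,1/2]$, nondecreasing on $[-3,-2]$, and equal to one on $[-2,0]$. Put
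$$
P(y):=y+\alpha(y')\gamma(y_N)e_N,\qquad f_2:=\det\nabla P=1+\alpha\gamma'.
$$
The set $\{|y'|\leq1/4,\ 0\leq y_N\leq1/2\}$ lies in $B_1$. Therefore $f_2\geq1$ on $V$, the function $f_2-1$ restricted to $V$ has compact support, and $\int_V(f_2-1)dy=|B_1|$.

Let $\Theta$ be given by Theorem \ref{Moser}. The map $P\circ\Theta\circ\Psi_1$ has Jacobian one. It equals $P\circ\Psi$ near $0$ and the identity near infinity, and it is bounded on bounded sets. Since $P$ preserves $y'$ and is the identity where $|y'|\geq1/4$, the set $P(V)$ misses $B(e_1/2,1/4)$. Conjugate by $y\mapsto12(y-e_1/2)$ and take $R$ large.
\end{proof}

The second lemma solves a transport equation outside finitely many holes. The holes are flat ellipsoids placed across the flow lines. Keep $R$ from Lemma \ref{Sigma}.

\begin{lemma}\label{Transport}
There are $\kappa\in]0,1[$ and $C>0$, depending only on $N$ and $R$, with the following property. Let $X$ be a smooth unit vector field on an open set $E$, let $M>0$ be continuous on $E$, and let $F\in C_c^\infty(E)$ satisfy $|F|\leq M$. For every small $h>0$ there are $\chi\in C_c^\infty(E)$ and finitely many affine maps
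$$
L_k(y)=z_k+h\,O_k(y',\kappa y_N),\qquad O_k\in SO(N),
$$
such that:
\begin{itemize}
\item[(i)] the ellipsoids $\E_k:=L_k(\overline{B_{R+1}})$ are disjoint and lie in $E${\rm;}
\item[(ii)] $X\cdot\nabla\chi=F$ in $E\setminus\cup_kL_k(B_1)${\rm;}
\item[(iii)] $|\chi|\leq ChM$ and $|\nabla\chi|\leq CM$.
\end{itemize}
The supports of $\chi$ and the ellipsoids stay in a fixed compact subset of $E$ as $h\to0$.
\end{lemma}
\begin{proof}
Take a smooth partition of unity $(\zeta_k)$ indexed by the points $x_k$ of the lattice $\frac h{8N}\mathbb{Z}^N$, with $\supp\zeta_k\subset B(x_k,h/4)$ and $|\nabla\zeta_k|\leq C/h$. Keep only the indices with $\zeta_kF\not\equiv0$. Everything below takes place within distance $Ch$ of $\supp F$. The terms $O(\cdot)$ are uniform in $k$ and may depend on $X$. Choose $O_k\in SO(N)$ with $O_ke_N=X(x_k)$.

\smallskip
\emph{Step} 1. \emph{We place the ellipsoids.} We take $z_k=x_k+t_kX(x_k)$, with $t_k\in[h,2h]$ chosen for one index after another. Then $\E_k\subset\overline{B(x_k,(R+3)h)}$, so $\E_k$ can meet $\E_l$ only if $|x_k-x_l|\leq2(R+3)h$. The number of such indices $l$ is at most some $m=m(N,R)$. Fix $\kappa:=1/(2m(4R+6))$.

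For these indices $|X(x_l)-X(x_k)|=O(h)$. For small $h$ it follows that
$$
|(x-z_l)\cdot X(x_k)|\leq(R+2)\kappa h\quad\hbox{for }x\in\E_l.
$$
On the other hand, $|(x-x_k)\cdot X(x_k)-t_k|\leq(R+1)\kappa h$ for $x\in\E_k$. Thus each ellipsoid already placed excludes an interval of values of $t_k$ of length at most $(4R+6)\kappa h$. The total excluded length is at most $h/2$, so $t_k$ can be chosen. This gives (i).

\smallskip
\emph{Step} 2. \emph{We integrate along the flow.} For $|y'|<h$ and $|t|<3h$, let $\Phi_k(y',t)$ be the flow of $X$ at time $t$ starting from $x_k+O_k(y',0)$. Then
$$
\Phi_k(y',t)=x_k+O_k(y',t)+O(h^2),\qquad\nabla\Phi_k=O_k+O(h).
$$
For small $h$, $\Phi_k$ is therefore a diffeomorphism onto its image, and the image of $\{|y'|<h/3,\ |t|<h/3\}$ contains $B(x_k,h/4)$. Fix a smooth function $\vartheta$ with $\vartheta=1$ on $]-\infty,-1/3]$ and $\vartheta=0$ on $[1/3,+\infty[$. Define
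$$
\chi_k(\Phi_k(y',t)):=\vartheta\Big(\frac{t-t_k}{\kappa h}\Big)\int_{-3h}^t(\zeta_kF)(\Phi_k(y',s))ds,
$$
and extend $\chi_k$ by zero. This is a smooth function with compact support.

In these coordinates $X\cdot\nabla$ is $\partial_t$. Hence $X\cdot\nabla\chi_k=\zeta_kF$ outside the image of $\{|y'|\leq h/3,\ |t-t_k|\leq\kappa h/3\}$. On that set,
$$
|L_k^{-1}\circ\Phi_k|\leq\sqrt2/3+O(h/\kappa)<1,
$$
so its image lies in $L_k(B_1)$. Thus $\chi:=\sum_k\chi_k$ satisfies (ii).

On a compact neighborhood of $\supp F$, the function $M$ is bounded below and uniformly continuous, and $\nabla F$ is bounded. So, for small $h$,
$$
|\zeta_kF|+h|\nabla(\zeta_kF)|\leq CM(x_k).
$$
It follows that $|\chi_k|\leq ChM(x_k)$ and $|\nabla\chi_k|\leq C\kappa^{-1}M(x_k)$. The supports of the $\chi_k$ have bounded overlap, and $M(x_k)\leq2M$ on $\supp\chi_k$. This gives (iii).
\end{proof}

\noindent\emph{Proof of Proposition {\rm\ref{Core}}.}
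We argue by downward induction on $j\in\{1,\dots,N+1\}$. The claim for $j$ is that the proposition holds under the additional hypothesis
\begin{equation}\label{Rows}
\Xi_i=\nabla v_i\quad\hbox{in }U\hbox{ for all }i<j.
\end{equation}
For $j=N+1$ take $w=v$. The case $j=1$ is the proposition. So let $j\leq N$, and assume the claim for $j+1$. Below, $C$ depends only on $N$, $p$ and $\beta$. Note that $M>0$, because $\Xi\neq0$.

Choose open sets with $D\subset U'\Subset U''\Subset U$, and a cut-off $\zeta\in C_c^\infty(U;[0,1])$ equal to one on $U''$.

\smallskip
\emph{Step} 1. \emph{We make the $j$-th row a gradient outside the holes.} Define a smooth unit vector field $X$ on $U$ as follows. If $j=N$, let $X:=Y(\Xi)/|Y(\Xi)|$. If $j<N$, let $X$ be the normalized component of $\Xi_j$ orthogonal to the space
$$
\Pi:={\rm span}\{\Xi_i:i\leq N-1,\ i\neq j\}.
$$
The function $F:=\zeta\,X\cdot(\Xi_j-\nabla v_j)$ belongs to $C_c^\infty(E)$, and $|F|\leq M$. Apply Lemma \ref{Transport} with a small $h$, and put
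$$
v^1:=v+\chi e_j,\qquad U_1:=U''\setminus\cup_kL_k(\overline{B_1}),\qquad E_1:=E\cap U_1.
$$
Then
\begin{equation}\label{Key}
X\cdot\nabla v^1_j=X\cdot\Xi_j\quad\hbox{in }U_1.
\end{equation}

We define a new field $\Xi^1$ on $U_1$. If $j=N$, let $\Xi^1:=\nabla v^1$. Its first $N-1$ rows are those of $\Xi$, by (\ref{Rows}), and (\ref{Key}) gives $\det\Xi^1=\det\Xi$.

If $j<N$, replace the row $\Xi_j$ by $\nabla v^1_j$, and let $Y^1$ be the cross product of the new first $N-1$ rows. By (\ref{Key}),
$$
\dist(\nabla v^1_j,\Pi)\geq X\cdot\nabla v^1_j=\dist(\Xi_j,\Pi),
$$
and so $|Y^1|\geq|Y(\Xi)|>0$. Replace also the last row by
$$
\Xi^1_N:=\Xi_N+\big(\det\Xi-Y^1\cdot\Xi_N\big)\frac{Y^1}{|Y^1|^2}.
$$
Then $\det\Xi^1=\det\Xi$. Since $|\det\Xi|\leq|Y^1||\Xi_N|$, we have $|\Xi^1_N|\leq3|\Xi_N|$.

In both cases,
\begin{equation}\label{NewData}
\Xi^1\in C^\infty(U_1;\FF),\qquad\det\Xi^1=\det\Xi,\qquad|\nabla v^1|+|\Xi^1|\leq CM.
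\end{equation}
The pair $(v^1,\Xi^1)$ satisfies (\ref{Rows}) with $j+1$ in place of $j$. Moreover, $\Xi^1=\nabla v^1$ outside $\supp\chi\cup\{\Xi\neq\nabla v\}$. Hence $E_1$ contains the closure in $U_1$ of $\{\Xi^1\neq\nabla v^1\}$.

\smallskip
\emph{Step} 2. \emph{We construct a volume-preserving map which avoids the holes.} For points $b_k\in B_1$, define
$$
\sigma(x):=L_k\big(b_k+\sigma_0(L_k^{-1}x-b_k)\big)\hbox{ on }\E_k,\qquad\sigma(x):=x\hbox{ elsewhere}.
$$
By Lemma \ref{Sigma}, $\sigma$ is smooth with Jacobian one, except for $\beta$-singularities at the points $a_k:=L_k(a+b_k)$. It maps $\E_k\setminus\{a_k\}$ into $\E_k\setminus L_k(B_2)$. In particular, $|\sigma-{\rm id}|\leq Ch$.

By Fubini's theorem and Lemma \ref{LemPsi},
$$
\int_{B_1}\int_{\E_k}|\nabla\sigma_0(L_k^{-1}x-b)|^pd\mu(x)\,db\leq\mu(\E_k)\int_{B_{R+2}}|\nabla\sigma_0|^pdy\leq C\mu(\E_k).
$$
The eccentricity of $L_k$ is fixed. We can therefore choose each $b_k$ so that $a_k\notin Z$ and $\int_{\E_k}|\nabla\sigma|^pd\mu\leq C\mu(\E_k)$. For small $h$, we also have $\max_{\E_k}M\leq2\min_{\E_k}M$. Summing over $k$ and adding the complement of the ellipsoids, we get
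\begin{equation}\label{Average}
\int M(\sigma)^p|\nabla\sigma|^pd\mu\leq C\int M^pd\mu.
\end{equation}

\smallskip
\emph{Step} 3. \emph{We apply the induction hypothesis.} Let $D_1$ be the closure of the image under $\sigma$ of $U'\setminus\{a_k\}_k$. For small $h$ it is a compact subset of $U_1$. Let $\mu_1$ be the image under $\sigma$ of the measure $|\nabla\sigma|^p\mu$. It is finite and concentrated on $D_1\cap E_1$. It is absolutely continuous, because $\sigma$ is a local diffeomorphism outside a finite set.

Let $S_k$ be the cluster set of $\sigma$ at $a_k$. It is a smooth image of the unit sphere, hence compact and negligible. Thus
$$
Z_1:=\sigma(Z)\cup\bigcup_kS_k
$$
is negligible. Apply the induction hypothesis to
$$
U_1,\ D_1,\ v^1,\ \Xi^1,\ E_1,\ CM,\ \mu_1,\ Z_1,\ \eps/2.
$$
We obtain a map $w^1$, defined near $D_1$, with a finite singular set $\Sigma_1\subset E_1\setminus Z_1$. Set
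$$
\Sigma:=U'\cap\big(\{a_k\}_k\cup\sigma^{-1}(\Sigma_1)\big),\qquad w:=w^1\circ\sigma\quad\hbox{on }U'\setminus\Sigma.
$$

The set $\sigma^{-1}(\Sigma_1)$ is bounded. It cannot accumulate at a regular point of $\sigma$. It cannot accumulate at $a_k$ either, because $\Sigma_1\cap S_k=\emptyset$. So $\Sigma$ is finite, and by construction $\Sigma\subset E\setminus Z$.

At a point of $\Sigma\cap\sigma^{-1}(\Sigma_1)$, the map $w$ has a $\beta$-singularity, since $\sigma$ is there a local diffeomorphism with Jacobian one. If $a_k\in U'$, then $S_k\subset D_1\setminus\Sigma_1$, so $w^1$ is smooth near $S_k$. Hence $w$ has a $\beta$-singularity at $a_k$ too.

It remains to check (i)--(iii). We have $w=v$ outside the union of $\supp\chi$, the ellipsoids, and a compact subset of $E_1$. Also,
$$
|w-v|\leq|w^1-v^1|\circ\sigma+|\chi|\circ\sigma+|v\circ\sigma-v|\leq\eps/2+O(h).
$$
This gives (i) for small $h$. Since $\det\nabla w=(\det\nabla w^1)\circ\sigma$, (ii) follows from (\ref{NewData}) and $|\sigma-{\rm id}|\leq Ch$. Finally, the induction hypothesis and (\ref{Average}) give
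$$
\int|\nabla w|^pd\mu\leq\int|\nabla w^1|^pd\mu_1\leq C\int M^pd\mu_1\leq C\int M^pd\mu,
$$
which is (iii).\hfill$\square$

\subsection{Proof of Proposition \ref{Vent}}
Let $a_1,\dots,a_m$ be the singular points of $w$. They lie in $\RR^N\setminus\Gamma$. Near $a_i$ write $w=H_i\circ\Psi\circ\psi_i$, where $\det\nabla\psi_i=s_i^N$ with $s_i>0$.

\smallskip
\emph{Step} 1. \emph{We align the singularities.} Choose points $b_1,\dots,b_m$ on distinct lines parallel to $e_N$, none of which meets $\Gamma$. Apply Lemma \ref{Germs} in $V=\RR^N\setminus\Gamma$ with $\phi_i(x):=\psi_i^{-1}(s_i(x-b_i))$. The map $\widetilde w:=w\circ\Lambda$ is smooth outside $\{b_1,\dots,b_m\}$, and
$$
\widetilde w(x)=H_i\big(\Psi(s_i(x-b_i))\big)\quad\hbox{near }b_i.
$$
By Lemma \ref{LemPsi} and the inequality $\varrho(y)\geq|y'|$, on every bounded set we have, for small $\eps$,
\begin{equation}\label{Needle}
|\partial_N\widetilde w(x)|\leq C\eps^{-\beta}\quad\hbox{if }\eps/2\leq|x'-b_i'|\leq\eps.
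\end{equation}

\smallskip
\emph{Step} 2. \emph{We shear along thin tubes.} Put $\widetilde\Omega:=\Lambda^{-1}(\Omega)$. Fix $\ell>0$ so large that no point $b_i-\ell e_N$ belongs to the closure of $\widetilde\Omega$. Let $\varphi\in C_c^\infty(\{|y'|<1\};[0,1])$ be equal to one for $|y'|\leq1/2$. For small $\eps$, the tubes $\{|x'-b_i'|\leq\eps\}$ are disjoint and miss $\Gamma$. Let $N_\eps$ be their union, and define
$$
T_\eps(x):=x+\ell\sum_i\varphi\Big(\frac{x'-b_i'}\eps\Big)e_N,\qquad w_\eps:=\widetilde w\circ T_\eps\circ\Lambda^{-1}.
$$
The map $T_\eps$ is a diffeomorphism with Jacobian one, and $T_\eps^{-1}(b_i)=b_i-\ell e_N$. Hence $w_\eps$ is smooth near $\overline\Omega$. It equals $w$ outside the closed set $\Lambda(N_\eps)$, which misses $\Gamma$. On $\Omega$, its values are bounded and its Jacobian stays in a compact subset of $J$, both independently of $\eps$. In particular, $w_\eps\in\Sm$.

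\smallskip
\emph{Step} 3. \emph{We estimate the energy in the tubes.} Fix a ball $B$ which contains $T_\eps(\widetilde\Omega)$ for all small $\eps$. The shear preserves volume and $x'$. Its large derivatives occur only where $\eps/2\leq|x'-b_i'|\leq\eps$, and in the chain rule they multiply only $\partial_N\widetilde w$. By (\ref{Needle}),
$$
\int_{\widetilde\Omega\cap N_\eps}|\nabla(\widetilde w\circ T_\eps)|^pdx\leq C\int_{B\cap N_\eps}|\nabla\widetilde w|^pdx+C\eps^{N-1-p-\beta p}.
$$
The right-hand side tends to zero. Since $\Lambda$ is fixed, we conclude that
$$
\int_{\Omega\cap\Lambda(N_\eps)}\big(1+|\nabla w_\eps|^p+|\nabla w|^p\big)dx\to0.
$$
Therefore $w_\eps\to w$ in $W^{1,p}(\Omega;\RR^N)$. By (C$_2$), $W(\nabla w_\eps)\to W(\nabla w)$ in $L^1(\Omega)$.\hfill$\square$

\section{Proof of Theorem \ref{ThNo}}

Both examples rest on familiar obstructions from degree theory. We may assume that $0\in\Omega$.

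\subsection{Case $N-1\leq p<N$}
Let $Q$ be an orthogonal reflection, and let $k>\max_{\overline\Omega}|x|^N$. Put
$$
u(x):=r(|x|)\,Q\frac x{|x|},\qquad r(s):=(k-s^N)^{1/N}.
$$
Then $u\in W^{1,p}(\Omega;\RR^N)$ and $\det\nabla u=-r'(r/s)^{N-1}=1$, where $s=|x|$.

Let $\Phi(y):=y/\sqrt{1+|y|^2}$. This field is bounded and has positive divergence. Let $\varphi\in C_c^\infty(\Omega)$ be nonnegative, nonzero, radial and nonincreasing. If $w$ is locally Lipschitz with $\det\nabla w\geq0$, Piola's identity gives
$$
-\int_\Omega\Phi(w)\cdot(\cof\nabla w\,\nabla\varphi)dx=\int_\Omega\varphi\,(\dive\Phi)(w)\det\nabla w\,dx\geq0.
$$
The left-hand side is continuous under strong convergence in $W^{1,N-1}$. For $w=u$ it equals
$$
\int_\Omega\frac r{\sqrt{1+r^2}}\Big(\frac rs\Big)^{N-1}\varphi'(s)\,dx<0.
$$
So $u$ is not a strong limit of such maps.

\subsection{Case $p\geq N$}
Consider the winding map
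$$
u(r\cos\vartheta,r\sin\vartheta,x_3,\dots,x_N):=\Big(\frac r{\sqrt2}\cos2\vartheta,\frac r{\sqrt2}\sin2\vartheta,x_3,\dots,x_N\Big).
$$
It is Lipschitz, $\det\nabla u=1$ a.e., and $|x|/\sqrt2\leq|u(x)|\leq|x|$. Its degree at $0$ is $2$ on every ball centered at the origin.

Suppose that $C^1$ maps $u_n$ with positive Jacobian converge to $u$ in $W^{1,p}$. Since $p>N-1$, a subsequence converges uniformly on almost every small sphere centered at $0$. Fix two such radii $r_1<r_2/4$, put $\Delta:=B_{r_2/2}$, and take $n$ large.

Then $u_n(\partial B_{r_2})$ misses $\overline\Delta$. So $u_n$ is a proper local homeomorphism from $B_{r_2}\cap u_n^{-1}(\Delta)$ to $\Delta$, hence a covering map. As $\Delta$ is simply connected, $u_n$ is injective on each component of this set.

We also have $u_n(\partial B_{r_1})\subset\Delta$. Since $u_n$ is open, $|u_n|$ attains its maximum over $\overline{B_{r_1}}$ on the boundary, so $u_n(\overline{B_{r_1}})\subset\Delta$. Thus $u_n$ is injective on $B_{r_1}$. But $\deg(u_n,B_{r_1},0)=2$ by uniform convergence on $\partial B_{r_1}$, a contradiction.\hfill$\square$

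\begin{remark}
The hypothesis on $\Gamma$ in Theorem \ref{ThS} cannot be dropped, because of cavitation \cite{ball82}. Take $\Omega=B_1$, $\Gamma=\partial\Omega$, $J=]0,+\infty[$, $g(x)=2^{1/N}x$, and $W(\xi)=|\xi|^p+(\det\xi)^2$ on $\DD$. Let $u=\Psi$ with $\beta=1$. Then $u\in\A$ has finite energy and $\int_\Omega\det\nabla u\,dx=|\Omega|$, whereas $\int_\Omega\det\nabla w\,dx=2|\Omega|$ for all $w\in\Sm$. Along a sequence as in (R$_1$), the Jacobians would converge in measure and be bounded in $L^2$. They would therefore converge in $L^1$, which is impossible.
\end{remark}

\end{document}
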